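\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Stein fillings of subcritically fillable contact manifolds]
{Subcritically fillable contact manifolds have a unique Stein filling up to diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\xi)$ be a closed connected contact manifold of dimension at least five with a subcritical Stein filling $W_0$. We prove that every Stein filling of $(M,\xi)$ is diffeomorphic to $W_0$, and that every flexible one is deformation equivalent to $W_0$. The fundamental group is arbitrary. It follows that subcritically fillable contact $5$-manifolds are classified by simple homotopy types of finite $2$-complexes with a class in $H^2$, and similarly in higher dimensions. In every odd dimension $\geq5$ we also obtain infinitely many non-contactomorphic contact structures on one manifold that are homotopic as almost contact structures and have exact symplectomorphic symplectizations.
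\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge3$, and contact manifolds are closed, connected, cooriented and of dimension $2n-1$. A Stein or Weinstein domain of dimension $2n$ is \emph{subcritical} if all its handles have index less than $n$. Two domains are \emph{deformation equivalent} if they become homotopic after a diffeomorphism.

\subsection*{Previous results}
Ding, Geiges and Zhang \cite{DGZ} classified the subcritically Stein fillable contact $5$-manifolds with finite cyclic fundamental group, and showed that their subcritical fillings are unique. This extended work of Bowden, Crowley and Stipsicz \cite{BCS}. For a general subcritically fillable $(M,\xi)$, the strongest uniqueness results I know of are the following.
\begin{itemize}
\item Barth, Geiges and Zehmisch, extending the Eliashberg--Floer--McDuff theorem, proved that all symplectically aspherical fillings are diffeomorphic if $M$ is simply connected, and in some further cases where the Whitehead group $\Wh(\pi_1M)$ vanishes \cite[Theorems 1.5, 1.7, 5.3]{BGZ}. For arbitrary $\pi_1M$ they proved that subcritical fillings are homotopy equivalent \cite[Theorem 1.6]{BGZ}.
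\item Zhou proved that the interiors of such fillings are diffeomorphic if $\pi_1M$ is abelian, and that the compact fillings are diffeomorphic if in addition $\Wh(\pi_1M)=0$ \cite[Theorem 1.2]{Zh}. Whether the compact filling is unique in general is question (2) in his introduction.
\end{itemize}

\subsection*{New results}
For Stein fillings we remove all hypotheses on the fundamental group. The new point is that the contact boundary controls Whitehead torsion.

\begin{mainthm}\label{A}
Suppose that $(M,\xi)$ has a subcritical Stein filling $W_0$, and let $W$ be any Stein or Weinstein filling of $(M,\xi)$. Then there is a diffeomorphism $W_0\to W$ under which the almost complex structures are homotopic. If $W$ is flexible, in particular if it is subcritical, then $W$ is deformation equivalent to $W_0$.
\end{mainthm}

This extends the classification of \cite{DGZ} to all fundamental groups and all dimensions $\ge5$. Consider pairs $(K,e)$, where $K$ is a finite connected CW complex of dimension at most $n-1$ and $e$ is a stable complex vector bundle over $K$. Call $(K,e)$ and $(K',e')$ \emph{equivalent} if some simple homotopy equivalence $K\to K'$ pulls $e'$ back to $e$.

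\begin{mainthm}\label{B}
Passing to the spine with its tangent bundle, and passing to the boundary, give bijections from the set of deformation classes of subcritical Stein domains of dimension $2n$ to
\begin{enumerate}
\item[(i)] the set of equivalence classes of pairs $(K,e)$, and
\item[(ii)] the set of contactomorphism classes of subcritically Stein fillable contact $(2n-1)$-manifolds.
\end{enumerate}
In particular, subcritically fillable contact $5$-manifolds correspond bijectively to finite connected $2$-complexes $K$ with a class $c_1\in H^2(K;\Z)$, up to simple homotopy equivalence preserving $c_1$.
\end{mainthm}

Courte \cite{Co1,Co2} found non-contactomorphic contact manifolds with exact symplectomorphic symplectizations. His examples are distinguished by their smooth or almost contact structures. The following ones are not. They also show that Theorem~\ref{A} really depends on the contact structure.

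\begin{mainthm}\label{C}
For each $n\geq3$ there is a closed $(2n-1)$-manifold with infinitely many pairwise non-contactomorphic contact structures that are homotopic as almost contact structures and have exact symplectomorphic symplectizations. They bound pairwise non-diffeomorphic flexible Stein domains, which are subcritical if $n\ge4$.
\end{mainthm}

Finally, uniqueness up to contactomorphism cannot be improved to uniqueness up to isotopy.

\begin{mainprop}\label{D}
On $S^2\times S^3$ there are infinitely many pairwise non-isotopic subcritically Stein fillable contact structures that are all contactomorphic and homotopic as almost contact structures.
\end{mainprop}

Thus the words ``up to isotopy'' in \cite[Theorems 1.1 and 1.2]{DGZ} should be read as referring to a fixed smooth filling with a fixed identification of its boundary. That is what the proof there gives.

Unlike \cite{BGZ,Zh}, we do not treat aspherical fillings that are not Weinstein. We also do not claim that the diffeomorphism in Theorem~\ref{A} is the identity on the boundary.

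\subsection*{Method}
Away from its skeleton, the completion $Z$ of $W$ agrees with a product $\widehat V\times\C$. We cut off a translation of the factor $\C$ near the skeleton. The resulting Floer complex over $\Z[\pi_1W]$ computes the torsion of a cobordism between copies of $\partial W_0$ and $\partial W$. As the cut-off region shrinks, the non-standard part of the graph of the translation collapses to a set of dimension at most $2n$ in $Z\times Z$. After a generic perturbation, the fixed points therefore gather in finitely many clusters. Each cluster contributes a complex that is defined over $\Z$ and acyclic, so it carries no torsion.

The idea of killing torsion by an action filtration with pieces defined over $\Z$ is due to Abouzaid and Kragh \cite{AK}. Our use of the Weinstein hypothesis was suggested by Kim's automatic simplicity lemma for closed Lagrangians \cite{Kim}.

\section{Quoted results}

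Up to deformation, Stein and Weinstein domains are interchangeable \cite{CE}, and we work with the latter. Besides standard Hamiltonian Floer theory and the $s$-cobordism theorem, we use the following results in dimension $2n\ge6$.
\begin{enumerate}
\item[(W1)] An almost complex cobordism with handles of index $\le n$, and with a compatible contact structure on its (possibly empty) negative end, has a flexible Weinstein structure with these handles. This structure extends the contact structure and lies in the given homotopy class \cite[Theorem 13.1]{CE}.
\item[(W2)] Two flexible Weinstein or Stein structures on a compact manifold are homotopic if their almost complex structures are \cite[Theorems 14.5, 15.14]{CE}. Subcritical structures are flexible.
\item[(W3)] A subcritical domain is deformation equivalent to $V\times D^2$, with corners rounded, for a Weinstein domain $V$ (Cieliebak; see \cite[Section 14.4]{CE} and \cite[Section 2.1]{BGZ}).
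\item[(W4)] Every Liouville filling of $\partial(V\times D^2)$ has vanishing symplectic cohomology over $\Z$ \cite[Theorem 1.1]{Zh}.
\end{enumerate}

\section{Torsion in Floer theory}

\subsection{Algebra}
Let $\Lambda=\Z[\pi]$ for a group $\pi$. Since $c_1$ need not vanish, our complexes are $\Z/2$-graded. They are finitely generated, free and based.

A contractible complex $C$ has a contraction $\Gamma$ with $\Gamma^2=0$ (replace $\Gamma$ by $\Gamma d\Gamma$). Its \emph{torsion} is the class in $\Wh(\pi)$ of the isomorphism $d+\Gamma\colon C_{\rm odd}\to C_{\rm even}$. Two such contractions are conjugate by a chain automorphism that is the identity on $\ker d$ and on $C/\ker d$, and hence is trivial in $K_1$. So the torsion is well defined. For $\Z$-graded complexes it is the usual Whitehead torsion. Call $C$ \emph{trivial} if it is contractible with zero torsion.
\begin{enumerate}
\item[(T1)] If two terms of a based short exact sequence are trivial, so is the third. Indeed, the third is contractible, and the sequence then splits after a triangular change of basis.
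\item[(T2)] If $C$ is an acyclic complex over $\Z$, then $C\otimes\Lambda$ is trivial, since $K_1(\Z)=\{\pm1\}$.
\end{enumerate}

\subsection{Floer complexes}
Let $(Z,\lambda)$ be the completion of a connected Liouville domain, with skeleton $\Sigma$, and put $\Lambda=\Z[\pi_1Z]$. Let $r$ be a radial coordinate on the symplectization $Z\setminus\Sigma$, extended by $0$ over $\Sigma$. The sets $\{r<\rho\}$ form a neighbourhood basis of $\Sigma$. Our conventions are that $\iota_{X_H}d\lambda=-dH$, the action is $\int\gamma^*\lambda-\int H\,dt$, and the differential lowers action. The time-one map of $H$ is $\phi_H$.

Fix $\varepsilon>0$ smaller than all Reeb periods of $\{r=1\}$. Let $\cH$ be the set of Hamiltonians on $\R/\Z\times Z$ that equal $\varepsilon r$ outside a compact set. Almost complex structures are compatible, may depend on $t$, and are cylindrical at infinity. In every sequence or path of such data below, these conditions at infinity hold outside one fixed compact set $Q=\{r\le\mathrm{const}\}$. By the maximum principle, all Floer cylinders stay in $Q$.

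A \emph{window} for $H$ is an open interval $I$ whose endpoints are not actions of $1$-periodic orbits. For regular $(H,J)$, let $CF^I(H;\Z)$ be the Floer complex of orbits with action in $I$, with the standard coherent orientations. To define $CF^I(H;\Lambda)$, lift the initial point of each orbit to the universal cover, and weight a cylinder $u$ by the deck transformation determined by the path $s\mapsto u(s,0)$. The notation $HF^I(H)$ always means homology over $\Z$. For degenerate $H$ it is defined by a small perturbation.

\begin{lem}\label{confine}
Let $E\subset Z$ be finite. Let $(H_k,J_k)$ be Floer data such that $J_k$ converges in $C^\infty$, and $H_k$ converges in $C^\infty$ on $\{|t|\le1/8\}$. Assume:
\begin{itemize}
\item[$(*)$] along any subsequence, if $\gamma_k$ are loops in $Q$ with $\|\dot\gamma_k-X_{H_k}(\gamma_k)\|_{L^2}\to0$, then $\dist(\gamma_k(0),E)\to0$.
\end{itemize}
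If $u_k$ are Floer cylinders for $(H_k,J_k)$ with energy tending to $0$, then
\[\sup_s\dist(u_k(s,0),E)\to0.\]
\end{lem}

\begin{proof}
Otherwise, after translating and passing to a subsequence, $\dist(u_k(0,0),E)\ge2d>0$. The equations are uniformly bounded on $\{|t|\le1/8\}$ and the energy is small, so the mean value inequality gives a uniform bound $|\partial_su_k(s,0)|\le C$. Hence $\dist(u_k(s,0),E)\ge d$ for $|s|\le d/C$. By $(*)$, the $L^2$-norm of $\partial_tu_k-X_{H_k}$ on these circles has a positive lower bound for large $k$. Then so does the energy, a contradiction.
\end{proof}

For large $k$ the paths $u_k(\cdot,0)$ thus lie in disjoint balls around the points of $E$. If we lift the generators to a fixed lift of each ball, all these cylinders have weight $1$. We then say that their count is \emph{defined over $\Z$}.

The same proof applies to continuation cylinders if the $s$-dependent data converge to a single pair $(H,J)$ and $H$ has finitely many $1$-periodic orbits. In that case $E$ is the set of their initial points.

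Versions of the next statement appear in \cite{Su,AK,PB}. We include the proof, following \cite{AK}, because we need windows and do not assume $c_1=0$.

\begin{prop}\label{invariance}
Let $H^\sigma\in\cH$, $\sigma\in[0,1]$, be a smooth path with nondegenerate ends and continuously varying windows $I^\sigma$. Then, for any regular almost complex structures, $CF^{I^0}(H^0;\Lambda)$ is trivial if and only if $CF^{I^1}(H^1;\Lambda)$ is.
\end{prop}

\begin{proof}
After a small generic perturbation of the path, every orbit is nondegenerate or of birth--death type. Then each $H^\sigma$ has finitely many orbits. Join the almost complex structures by a path $J^\sigma$. By compactness of $[0,1]$, it suffices to compare two regular pairs sufficiently close to a given $(H^\sigma,J^\sigma)$.

Their orbits fall into groups according to the nearby action value of $H^\sigma$. The continuation maps in both directions, and the homotopies from their composites to the identity, raise action by an arbitrarily small amount. So they preserve the filtration by these groups, and continuation induces an equivalence on each filtration quotient. The cylinders counted in a quotient have arbitrarily small energy. By Lemma~\ref{confine}, the cone of the induced equivalence is defined over $\Z$. By (T2) and (T1), the cone of the whole continuation map is trivial. Now apply (T1) again.
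\end{proof}

For any $H\in\cH$ with a window $I$, we call $(H,I)$ \emph{trivial} if the $\Lambda$-complex of a small regular perturbation is trivial. By the proposition, this is well defined and invariant along paths $(H^\sigma,I^\sigma)$.

\subsection{Spectral estimates}
For a compactly supported Hamiltonian $G$, Floer homology is defined by adding an arbitrarily small positive slope at infinity. It is isomorphic to $H^*(Z;\Z)$. Let $c(G)$ be the infimum of those $a$ for which the unit comes from $HF^{<a}(G)$. Let $\overline G$ generate the inverse flow, and put
\[\|\phi_G\|=\max\{c(G),c(\overline G)\}.\]
This number depends only on $\phi_G$, is subadditive, is invariant under Hamiltonian conjugation, and is at most $\max|G|$; see \cite{Sch,FS}. We also use the pair-of-pants product, which is associative and unital and respects the sum of the action filtrations; see \cite{Sch,FS}, and \cite{Ri} for orientations.

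The next lemma is the argument of Kislev and Shelukhin \cite{KS}.

\begin{lem}\label{factor}
Let $H,H'\in\cH$ satisfy $\|\phi_{H'}\phi_H^{-1}\|<\eta$. Then the natural map $HF^I(H)\to HF^{I+2\eta}(H)$ factors through $HF^{I+\eta}(H')$, whenever the three intervals are windows.
\end{lem}

\begin{proof}
Let $G$ generate $\phi^t_{H'}(\phi^t_H)^{-1}$. Choose $x\in HF^{<\eta}(G)$ and $\bar x\in HF^{<\eta}(\overline G)$ that map to the units. Multiplication by $x$ and by $\bar x$ gives maps
\[HF^I(H)\to HF^{I+\eta}(H')\to HF^{I+2\eta}(H).\]
The composite is multiplication by $\bar x x\in HF^{<2\eta}(0)=HF(0)$, which is the unit.
\end{proof}

The following estimate is due to Benedetti and Kang \cite{BK}.

\begin{lem}\label{small}
If $SH^*(Z;\Z)=0$, there is a constant $\kappa$ such that $\|\phi_G\|\le2\kappa\rho$ whenever $G$ is supported in $\{r<\rho\}$.
\end{lem}

\begin{proof}
Choose a slope $\kappa$, not a Reeb period, at which the unit dies. Let $g(r)$ be convex, zero for $r\le\rho$, and of slope $\kappa$ for $r\ge2\rho$. Compare $G+\delta g$, for small $\delta>0$, with $G+g$. Their orbits in $\{r\geq\rho\}$ have action at most $2\kappa\rho$.

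Let $a>2\kappa\rho$ be a number that is not an action value. By the maximum principle, cylinders between orbits of action greater than $a$ stay in $\{r\le\rho\}$, where the Hamiltonians agree. So continuation is an isomorphism on $HF^{(a,\infty)}$. The unit dies in $HF(G+g)$, hence also in $HF^{(a,\infty)}(G+\delta g)$. It therefore comes from $HF^{<a}(G+\delta g)$. The same applies to $\overline G$.
\end{proof}

\section{A translation with a shrinking obstacle}

Let $W_0$ and $W$ be as in Theorem~\ref{A}. By (W3), we may take the completion of $W_0$ to be
\[Z_0=\widehat V\times\C,\qquad \lambda=\lambda_V+\tfrac12(x\,dy-y\,dx).\]
Its points are written $(v,z)$, with $z=x+iy$. Its skeleton is $\Sigma_0=\Sigma_V\times\{0\}$, where $\Sigma_V$ is the skeleton of $V$. Let $Z$ be the completion of $W$, with skeleton $\Sigma$. A contactomorphism of the boundaries gives an identification
\[Z\setminus\Sigma=Z_0\setminus\Sigma_0\]
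preserving $\lambda$. We regard a neighbourhood of $\Sigma_0$ in $Z_0$ also as a neighbourhood of $\Sigma$ in $Z$, by replacing $\Sigma_0$ with $\Sigma$.

\subsection{The function $F$}
There are a Morse function $F$ and a radial coordinate $r$ on $Z_0$ such that
\begin{itemize}
\item $F=-y$ on $V\times\{|z|\le1\}$, so that $X_F=\partial_x$ there;
\item $F=r$ outside a compact set;
\item all critical values of $F$ are less than $-1/2$.
\end{itemize}
To see this, start with $h(v)-y+\beta(|z|)$. Here $h$ vanishes on $V$, is radially increasing without critical points outside $V$, and is linear at infinity. The function $\beta$ is convex, zero on $[0,1]$, and quadratic at infinity. All critical values of this sum are at most $-1$. Its derivative along the Liouville field is positive outside a compact set, so we can interpolate to a large multiple of a radial coordinate without creating critical points. Call this multiple $r$, and perturb the function near its critical set to make it Morse.

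Fix $0<\varepsilon<1/4$ so small that $X_F$ has no nonconstant periodic orbit of period at most $2\varepsilon$. Put $I_0=(-\varepsilon/2,\varepsilon/2)$. In $Z$ define
\[R_-=\Sigma_V\times[-\varepsilon,0),\qquad R_+=\Sigma_V\times(0,\varepsilon],\qquad A_\pm=\Sigma\cup R_\pm .\]
The sets $A_\pm$ are compact.

\begin{lem}\label{tame}
We may assume that each $A_\pm$ has a closed subset that is a finite union of immersed manifolds of dimension less than $n$, and whose complement in $A_\pm$ is an embedded $n$-manifold.
\end{lem}

\begin{proof}
After Weinstein homotopies, the critical handles of $W$ and of $V$ are attached last and simultaneously. Let $\Sigma'\subset\Sigma$ and $\Sigma_V'\subset\Sigma_V$ be the skeleta of the subcritical parts. They are closed, and their complements in $\Sigma$ and $\Sigma_V$ are embedded manifolds of dimension $n$ and $n-1$.

The belt spheres of the critical handles of $W$ have dimension $n-1$. The Liouville-invariant set $\Sigma_V\times(\R\setminus0)$ meets $M$ in a compact finite union of manifolds of dimension at most $n-1$. Since $2(n-1)<\dim M$, we can make it miss the belt spheres by changing the boundary identification by a small contact isotopy. Its backward Liouville flow then enters the subcritical part of $W$ in uniformly bounded time. So the closure of $R_\pm$ meets $\Sigma$ only in $\Sigma'$. The required subset is the union of $\Sigma'$, the part of $R_\pm$ over $\Sigma_V'$, and $\Sigma_V\times\{\pm\varepsilon\}$.
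\end{proof}

\subsection{Cutting off}
Let $\zeta_k\colon V\to[0,1]$ equal $1$ near $\Sigma_V$, with supports in $\Int V$ shrinking to $\Sigma_V$ as $k\to\infty$. Let $\chi\colon\C\to[0,1]$ equal $1$ near $0$, with support in the open unit disc. For $k\geq4$ choose $0<\delta_k\le1/k$ with $\delta_k\max|X_{\zeta_k}|\le1/k$. Put
\[B_k=\supp\zeta_k\times\{|z|\le\delta_k\},\qquad F_k=F+y\,\zeta_k(v)\,\chi(z/\delta_k).\]
The function $F_k$ vanishes near $\Sigma_0$, so it defines a smooth function on $Z$. It equals $F$ outside $B_k$.

Let $T_k$ be the time-$\varepsilon$ flow of $F_k$ on $Z$, and let $T$ be that of $F$ on $Z_0$. Call $p\in Z$ \emph{special} (for $k$) if its $F_k$-trajectory of duration $\varepsilon$ meets $B_k$. If $p$ is not special, then $T_kp=Tp$. Define subsets of $Z\times Z$ by
\begin{gather*}
\cB^\circ=(A_-\times\Sigma)\cup(\Sigma\times A_+),\\
D=\{((v,s),(v,s')): v\in\Sigma_V,\ -\varepsilon\le s<0<s'\le\varepsilon\},\qquad \cB=\cB^\circ\cup D.
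\end{gather*}
Both $\cB^\circ$ and $\cB$ are compact, and $D$ has dimension at most $n+1<2n$.

\begin{lem}\label{limit}
\textup{(a)} Along the trajectory of duration $\varepsilon$ of a special point, $|\lambda(X_{F_k})-F_k|\le C/k$, with $C$ independent of $k$.

\textup{(b)} If $p_k$ is special for $k$, then every limit point of $(p_k,T_kp_k)$ lies in $\cB$.
\end{lem}

\begin{proof}
Near $\Sigma$ the function $F_k$ vanishes. On the rest of $B_k$, the $V$-component of $X_{F_k}$ has norm at most $1/k$, and the $\C$-component is bounded independently of $k$. On the rest of $V\times\{|z|\le1\}$ the vector field is $\partial_x$.

So the trajectory of a special point stays in $B_k+[-\varepsilon,\varepsilon]$, where addition means translation in $x$. It starts in $B_k+[-\varepsilon,0]$ and ends in $B_k+[0,\varepsilon]$. Its $v$-coordinate moves by at most $\varepsilon/k$. This proves (b).

On $B_k$, the estimate (a) follows from the bounds above and $|z|\le1/k$. On the rest of the trajectory, the expression equals $y/2$, and $|y|\le1/k$.
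\end{proof}

\subsection{Generic perturbations}
Let $U$ be the neighbourhood $\Int V\times\{|z|<\varepsilon/4\}$ of $\Sigma$. Let $\psi$ be a Hamiltonian diffeomorphism generated with compact support in $U$, and let $S_\psi$ be the compactly supported primitive of $\psi^*\lambda-\lambda$. Then $S_\psi(q)$ is the action of the trajectory starting at $q$, and $S_{\phi\psi}=S_\phi\circ\psi+S_\psi$. Call $\psi$ \emph{admissible} if $\max|S_\psi|<\varepsilon/2$. Put
\[E(\psi)=\{(p,q)\in\cB:\psi(q)=p\}.\]
The \emph{action} of $(p,q)\in E(\psi)$ is $S_\psi(q)$. Let $\cS(\psi)$ be the set of these actions. Call an admissible $\psi$ \emph{generic} if $E(\psi)$ is finite, is contained in $\cB^\circ$, and its points have distinct actions.

\begin{lem}\label{generic}
Every admissible $\psi$ can be made generic by composing it with the time-one map of an arbitrarily $C^\infty$-small Hamiltonian supported in $U$.
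\end{lem}

\begin{proof}
Since $A_-\cap A_+=\Sigma$, the set $A_-\cap\psi(A_+)$ is a compact subset of $U$. Choose finitely many Hamiltonians supported in $U$ whose vector fields span the tangent spaces along this set. Apply Sard's theorem to their small linear combinations. We may then assume that the graph $\{(\psi(q),q)\}$ misses $D$, and that $A_-$ and $\psi(A_+)$ meet only in the $n$-dimensional parts from Lemma~\ref{tame}, transversely. Their intersection is compact and discrete, hence finite.

Finally, compose with the flow of a small function that is locally constant near this finite set. This leaves $E(\psi)$ unchanged and shifts its actions independently.
\end{proof}

\subsection{The Hamiltonians}
We generate $\psi T_k$ by a Hamiltonian that runs the $k$-dependent part in a very short time. This is what makes $(*)$ hold.

Choose $R$ large, with $F=r$ on $\{F\ge R-1\}=\{r\ge R-1\}$. Choose $b\colon\R\to\R$ with $b=0$ on $(-\infty,R]$, $b(s)=s$ for large $s$, and $0\le b'\le2$. On $Z$ put
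\[H_\infty=\varepsilon\, b(F_k),\qquad L_k=\varepsilon F_k-H_\infty .\]
The function $H_\infty$ is independent of $k$ and supported in $\{r\ge R\}$. It Poisson commutes with $L_k$. The $L_k$ are supported in a fixed compact set.

Let $C_k\geq1$ bound the derivatives of the flow of $L_k$ for times in $[-1,1]$. Choose $0<\theta_k<1/8$ with $C_k^2\sqrt{\theta_k}\to0$. Choose $\mu_k(t)\ge0$ of integral $1$, supported in $[1/4,1/4+\theta_k]$. For admissible $\psi$, choose a generating Hamiltonian $P$ supported in $[1/2,3/4]\times U$, and set
\[H_k^\psi=H_\infty+\mu_k(t)L_k+P_t\in\cH .\]
Its time-one map is $\psi T_k$.

\begin{lem}\label{orbits}
\textup{(a)} A $1$-periodic orbit of $H_k^\psi$ is either constant at a critical point of $F$, with action greater than $\varepsilon/2$, or starts at a special point $p$ and has action within $C/k$ of $S_\psi(T_kp)$. Hence $I_0$ is a window for large $k$, and as $k\to\infty$ the actions in $I_0$ accumulate only at $\cS(\psi)$.

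\textup{(b)} If $\psi$ is generic, then the $H_k^\psi$ satisfy $(*)$ for the finite set $E$ consisting of the critical points of $F$ and the first coordinates of the points of $E(\psi)$.
\end{lem}

\begin{proof}
(a) Let $p=\psi(T_kp)$ with $p$ not special. If $p\in U$, then $Tp=\psi^{-1}p$ also lies in $U$. This is impossible, because $Tp=p+\varepsilon$. So $p\notin U$ and $Tp=p$. By the choice of $\varepsilon$, the point $p$ is critical for $F$, and its action is $-\varepsilon F(p)>\varepsilon/2$. The statements about special points follow from Lemma~\ref{limit}.

(b) Let $\gamma_k$ be loops as in $(*)$, with $L^2$-errors $e_k\to0$. Put $p_k=\gamma_k(1/4)$ and $q_k=\gamma_k(1/4+\theta_k)$. Pass to a subsequence with $p_k\to p$ and $q_k\to q$. Pulling $\gamma_k$ back by the flow of $\mu_kL_k$ and applying the Cauchy--Schwarz inequality gives
\[\dist(q_k,\phi_{L_k}p_k)\le C_k^2\Bigl(\sqrt{\theta_k}\,e_k+\theta_k\max_Q|X_{H_\infty}|\Bigr)\longrightarrow0.\]
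On the remaining time interval the vector field does not depend on $k$, so $p=\psi\phi_{H_\infty}(q)$. Since $T_k=\phi_{H_\infty}\phi_{L_k}$, it follows that $T_kp_k\to\psi^{-1}p$.

If infinitely many $p_k$ are special, then $(p,\psi^{-1}p)\in E(\psi)$ by Lemma~\ref{limit}(b). Otherwise $p\notin U$, since $p_k$ and $Tp_k$ cannot both lie in $U$. Then $Tp=p$, so $p$ is critical for $F$. In both cases $p\in E$ and $H_\infty$ vanishes near $p$. Hence $\gamma_k(0)\to p$.
\end{proof}

\section{Proof of Theorem~\ref{A}}

\subsection{The clusters are acyclic}
Let $\psi$ be generic. Call $\alpha\in\cS(\psi)$ \emph{null} if $HF^I(H_k^\psi)=0$ for all large $k$. Here $I\subset I_0$ is an open interval around $\alpha$ whose closure contains no other point of $\cS(\psi)$. By Lemma~\ref{orbits}(a), the choice of $I$ does not matter.

\begin{prop}\label{null}
For every generic $\psi$, every $\alpha\in\cS(\psi)$ is null.
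\end{prop}

\begin{proof}
Let $\alpha$ be the action of $(p_0,q_0)\in E(\psi)$. Choose $a>0$ such that distinct points of $\cS(\psi)$ are more than $4a$ apart and $\max|S_\psi|+4a<\varepsilon/2$. Put $N=[\alpha-a/2,\alpha+a/2]$ and $\eta=a/10$. Note that $\cS(\psi)+a$ is disjoint from $N$. It suffices to find a generic $\psi''$ such that
\begin{equation}\label{goal}
\|\psi''\psi^{-1}\|<\eta\quad\text{and every point of $\cS(\psi'')\cap N$ is null.}
\end{equation}
Indeed, take $I=(\alpha-\ell,\alpha+\ell)$ with $a/4<\ell<a/3$, such that the endpoints of $I+\eta\subset N$ avoid $\cS(\psi'')$. For large $k$, the natural map $HF^I(H_k^\psi)\to HF^{I+2\eta}(H_k^\psi)$ is an isomorphism, since both windows contain the same orbits. By Lemma~\ref{factor} it factors through $HF^{I+\eta}(H_k^{\psi''})$. This group vanishes for large $k$, by \eqref{goal} and the action filtration. So $\alpha$ is null.

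For small $\rho>0$, take $G=g(r)$ supported in $\{r<\rho\}\subset U$ with
\[g=-a\ \text{near }0,\qquad -a\le g\le0,\qquad 0\le rg'\le a.\]
Such a function exists because $\int_0^\rho dr/r=\infty$. The map $\phi=\phi_G$ preserves $r$ and is the identity near $\Sigma$. The function $S_\phi=rg'-g$ takes values in $[0,2a]$ and equals $a$ on $\Sigma$. Both $\phi\psi$ and $\psi\phi$ are admissible. By (W4) and Lemma~\ref{small}, we have $\|\psi\phi\psi^{-1}\|=\|\phi\|<\eta/2$ when $\rho$ is small.

\smallskip
\emph{Case 1: $q_0\notin\Sigma$.} Put $\psi'=\phi\psi$. We claim that, for small $\rho$, no point $(p,q)\in E(\psi')\cap\cB^\circ$ has action in $N$.

If $p\in\Sigma$, then $\psi(q)=p$, and the action lies in $\cS(\psi)+a$. Otherwise $q\in\Sigma$, and $\psi(q)=\phi^{-1}(p)$ lies in $A_-\cup\{r\le\rho\}$. By compactness, as $\rho\to0$ all such $q$ approach the set of $q_1\in\Sigma$ with $\psi(q_1)\in A_-$. The pairs $(\psi(q_1),q_1)$ belong to $E(\psi)$ and differ from $(p_0,q_0)$. So $|S_\psi(q)-\alpha|>3a$ for small $\rho$, and hence $S_{\psi'}(q)\notin N$. This proves the claim.

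Since $\cB^\circ$ and $N$ are compact, the claim persists under small perturbations of $\psi'$. Lemma~\ref{generic} therefore gives a generic $\psi''$ satisfying \eqref{goal}, with $\cS(\psi'')\cap N=\emptyset$. This settles Case~1 for every generic $\psi$.

\smallskip
\emph{Case 2: $q_0\in\Sigma$.} Put $\psi'=\psi\phi$. The points of $E(\psi')$ in the compact set $A_-\times\Sigma$ have actions in $\cS(\psi)+a$, hence outside $N$. So for a sufficiently small generic perturbation $\psi''$ of $\psi'$, every $(p,q)\in E(\psi'')$ with action in $N$ has $q\notin\Sigma$. These actions are null by Case~1 applied to $\psi''$. Thus \eqref{goal} holds.
\end{proof}

\subsection{The Floer complex is trivial}
Apply Lemma~\ref{generic} to the identity. This gives a generic $\psi$, generated by a Hamiltonian $P$ so small that $|S_{\phi_{sP}}|\le\varepsilon/4$ for all $s\in[0,1]$.

Take regular perturbations of the $H_k^\psi$ whose size tends to zero sufficiently fast, with convergent almost complex structures. They satisfy the hypotheses of Lemma~\ref{confine}, by Lemma~\ref{orbits}(b) and because $H_k^\psi=H_\infty$ for $|t|\le1/8$. For large $k$, the $\Lambda$-complex in the window $I_0$ has an action filtration with one quotient for each $\alpha\in\cS(\psi)$. The energies of the cylinders counted in a quotient tend to zero, so the quotient is defined over $\Z$ for large $k$. The underlying integral complex is acyclic by Proposition~\ref{null}. By (T2) and (T1), the pair $(H_k^\psi,I_0)$ is trivial.

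Fix a large $k$, and apply Proposition~\ref{invariance} to three successive deformations.
\begin{enumerate}
\item Scale $P$ to zero. By Lemma~\ref{orbits}(a), $I_0$ remains a window.
\item Deform $\mu_k$ linearly to the constant $1$. This changes neither the time-one map nor the actions.
\item Pass to $H_\infty+\sigma L_k$, with $\sigma$ decreasing from $1$ to a small positive number, and use the windows $\sigma I_0$.
\end{enumerate}
In the third deformation, the orbits are closed trajectories of $F_k$ of duration in $(0,2\varepsilon]$. Those that meet $B_k$ have duration $\sigma\varepsilon$, and by Lemma~\ref{limit}(a) their action is at most $C\sigma\varepsilon/k$ in absolute value. The others are critical points of $F$, with action greater than $\sigma\varepsilon/2$. So $\sigma I_0$ is indeed a window.

The last Hamiltonian equals $\sigma\varepsilon F_k$ on $\{r\le R\}$. For $J$ cylindrical on $\{r\geq R-1\}$, all its Floer cylinders stay in $\{r\le R\}$. Put
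\[X=\{-1/2\le F_k\le1/2\}\subset Z,\qquad \partial_\pm X=\{F_k=\pm1/2\},\]
and perturb $F_k$ slightly in $\Int X$ to a Morse function. For sufficiently small $\sigma$, only constant orbits occur during this perturbation, and $\sigma I_0$ remains a window. Moreover, for a suitable $t$-independent $J$ and small $\sigma$, the cylinders counted by the differential are exactly the rigid gradient lines \cite{SZ}. We conclude:
\begin{equation}\label{morse}
\text{the Morse complex of $(X,\partial_+X)$ over $\Z[\pi_1Z]$ is trivial.}
\end{equation}

\subsection{The $s$-cobordism}
Put $N_-=\{F_k\le-1/2\}$ and $N_+=N_-\cup X$. The domain $N_-$ lies in $Z\setminus\Sigma=Z_0\setminus\Sigma_0$. The function $F$ has no critical value $\ge-1/2$, so $N_-$ is isotopic in $Z_0$ to a large sublevel set of $r$, and hence to $W_0$. Likewise, $F_k$ has no critical value $\geq1/2$, so $N_+$ is isotopic in $Z$ to $W$.

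Since $n\ge3$, the boundary of a Weinstein domain has the same fundamental group as the domain. Thus the inclusions of $Z\setminus\Sigma$ into $Z_0$ and into $Z$ are isomorphisms on $\pi_1$. The same therefore holds for $N_-\subset N_+$. It also holds for $\partial_\pm X\subset N_\pm$. By van Kampen's theorem, it holds for $X\subset N_+$, and hence for $\partial_\pm X\subset X$.

Now \eqref{morse} and Poincar\'e duality show that $X$ is an $h$-cobordism with zero torsion. Its dimension is at least $6$, so it is a product. The inclusion $N_-\to Z$ is therefore isotopic, through embeddings, to a diffeomorphism onto $N_+$. The symplectic forms of $Z_0$ and $Z$ agree on $N_-$. So the resulting diffeomorphism
\[W_0\cong N_-\cong N_+\cong W\]
preserves the homotopy class of the almost complex structure. The last assertion of Theorem~\ref{A} follows from (W2). \qed

\section{Proof of Theorem~\ref{B}}

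The map to (ii) is well defined by Gray stability, surjective by definition, and injective by Theorem~\ref{A}. The statement about (i) is the theory of stable thickenings \cite{Wa}, as used in \cite{BCS,DGZ}. We give the argument in order to keep track of the complex structure.

\emph{Surjectivity.} Represent $e$ by a complex bundle $E$ of rank $n$. We build a $2n$-dimensional handlebody with one handle for each cell of $K$, together with a real isomorphism from its tangent bundle to $E$. The attaching map of a $j$-cell, $j\le n-1$, is homotopic to an embedding in the boundary, by general position. The trivialization of $E$ over the cell gives a stable normal framing of this sphere. It comes from an actual framing, because $\pi_{j-1}(\mathrm O(2n)/\mathrm O(2n-j))=0$. Attach the handle with this framing. The result is an almost complex handlebody realizing $(K,e)$, and (W1) makes it a subcritical domain.

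\emph{Injectivity.} Let $f\colon W\to W'$ be a simple homotopy equivalence of subcritical domains that preserves the stable complex tangent bundle. In this range of dimensions, it is covered by a complex isomorphism $TW\to TW'$. By Smale--Hirsch theory, this bundle map is homotopic through real isomorphisms to the differential of an immersion into $\Int W'$. Since $2(n-1)<2n$, we may assume that the immersion is injective on the spine. After shrinking $W$ towards its spine, it is an embedding.

By van Kampen's theorem, excision and duality, the complement of the image is an $h$-cobordism with torsion $\tau(f)=0$. So the embedding is isotopic to a diffeomorphism, under which the almost complex structures are homotopic. Now apply (W2).

Finally, stable complex bundles over a connected $2$-complex are classified by $c_1$. \qed

\section{Proof of Theorem~\ref{C}}

Let $K$ be the presentation complex of
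\[\pi=\langle s,t\mid s^4,\ [s,t]\rangle=\Z/4\times\Z,\]
and put $\Lambda=\Z[\pi]$. The group $\Aut(\pi)$ is finite. The use of Nil groups of such products to produce many simple homotopy types follows Nagy, Nicholson and Powell \cite{NNP}.

\begin{lem}\label{theta}
The torsions of all self-homotopy equivalences of $K$ lie in a finitely generated, $\Aut(\pi)$-invariant subgroup $\Theta\subset\Wh(\pi)$.
\end{lem}

\begin{proof}
By the composition formula and the finiteness of $\Aut(\pi)$, it suffices to treat equivalences that induce the identity on $\pi$. Such an equivalence is homotopic to one that is the identity on the $1$-skeleton. Let $\Lambda^2\xrightarrow{\partial_2}\Lambda^2\xrightarrow{\partial_1}\Lambda$ be the cellular complex of the universal cover. The torsion is then the class of a matrix in the group
\[\mathcal G=\{A\in\mathrm{GL}_2(\Lambda):\partial_2A=\partial_2\}.\]

The ring $\Lambda$ embeds in $\Z[t^{\pm1}]^2\times\Z[i][t^{\pm1}]$, so $\Lambda^\times$ is finitely generated. It therefore suffices to show that the elements of $\mathcal G$ with determinant $1$ have finitely generated image in $\Wh(\pi)$.

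Both $\partial_1$ and $\partial_2$ have an entry $\pm(t-1)$. So $\partial_2$ has rank one over the fraction field of each of the three factors. It follows that $A\in\mathcal G$ acts on $\pi_2K=\ker\partial_2$ as multiplication by $\det A$. If $\det A=1$, then $A=1+\vartheta$, where $\vartheta\colon\Lambda^2\to\pi_2K$ vanishes on $\pi_2K$. Such maps $\vartheta$ are the cocycles for $H^2(\pi;\pi_2K)$, and $\vartheta\mapsto[1+\vartheta]\in\Wh(\pi)$ is additive. A coboundary $\vartheta=\vartheta'\partial_2$ gives a chain map homotopic to the identity, so its torsion is zero.

The image is thus a quotient of $H^2(\pi;\pi_2K)=\mathrm{Ext}^2_\Lambda(\Z,\pi_2K)$. Since $\Lambda$ is commutative and Noetherian, this is a finitely generated $\Lambda$-module with trivial $\pi$-action. Hence it is a finitely generated group.
\end{proof}

By the Bass--Heller--Swan decomposition, $\Wh(\pi)$ contains the direct sum of two copies of $NK_1(\Z[\Z/4])$. They come from polynomials in $t$ and in $t^{-1}$, so the standard involution interchanges them. The group $NK_1(\Z[\Z/4])$ is not finitely generated \cite{We}. Hence the subgroup $\{\sigma-\bar\sigma:\sigma\in\Wh(\pi)\}$ is not finitely generated, and it has infinite image in $\Wh(\pi)/\Theta$. Choose elements $\tau_j=\sigma_j-\bar\sigma_j$, $j\ge1$, whose images lie in distinct $\Aut(\pi)$-orbits.

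Let $W_0$ be the subcritical domain of dimension $2n$ corresponding to $(K,0)$, with boundary $(M,\xi_0)$. Let $Y_j$ be an $h$-cobordism on $M$ with torsion $\sigma_j$. Its double $X_j$ is an $h$-cobordism from $M$ to $M$. Since $\dim M$ is odd, the torsion of $X_j$ is $\tau_j$ \cite[\S11]{Mi}.

Choose a nowhere vanishing vector field on $Y_j$ that points inwards along $M$ and outwards along the other end. It splits $TY_j$ as $E\oplus\R$, with $E$ tangent to the boundary. The complex structure over $M$ extends over $Y_j$, because $M$ is a deformation retract. Reversing the vector field on the second half of $X_j$ identifies $TX_j$ with the pull-back of $E\oplus\R$ under the folding map. So $X_j$ has an almost complex structure that induces the same almost contact structure on both ends.

The cobordism $X_j$ has a decomposition with handles of index $2$ and $3$. By (W1), $W_j=W_0\cup X_j$ is a flexible domain, and it is subcritical if $n\ge4$. Its boundary contact structure $\xi_j$ on $M$ is homotopic to $\xi_0$ as an almost contact structure. Contact manifolds joined by a flexible Weinstein $h$-cobordism have exact symplectomorphic symplectizations \cite{Co1}. So all the $\xi_j$ have exact symplectomorphic symplectizations.

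A diffeomorphism $W_i\to W_j$ would give a self-equivalence of $K$ with torsion $\alpha_*\tau_i-\tau_j$, for some $\alpha\in\Aut(\pi)$. By Lemma~\ref{theta}, this forces $i=j$.

Finally, suppose that $f\colon(M,\xi_i)\to(M,\xi_j)$ is a contactomorphism. Let $X'$ be the $h$-cobordism inverse to $X_i$, with a flexible Weinstein structure extending $\xi_i$. By (W2), the domain $W_i\cup X'$ is deformation equivalent to $W_0$. Hence $W_j\cup_fX'$ is a Weinstein filling of $(M,\xi_0)$. By Theorem~\ref{A}, it is diffeomorphic to $W_0$. The inclusion $W_0\to W_j\cup_fX'$ has torsion $\tau_j-f_*\tau_i$, and composing it with this diffeomorphism gives a self-equivalence of $W_0$. So $\tau_j-f_*\tau_i\in\Theta$, and again $i=j$. \qed

\section{Proof of Proposition~\ref{D}}

Let $W_0\cong S^2\times D^4$ be the standard Stein domain in $T^*S^2\times\C$, with boundary $(M,\xi)$. The zero section of $T^*S^2$ has nonzero self-intersection. So there is a compactly supported closed $2$-form $w$ on $T^*S^2$ with integral $1$ over the zero section. Pull it back to $T^*S^2\times\CP^1$, where it satisfies $w^3=0$.

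Let $g$ be an orientation-preserving diffeomorphism of $M$ that acts trivially on $H^2(M)$. Choose a closed form $\tilde w$ on $M\times[0,1]$ equal to $w|_M$ near one end and to $g^*(w|_M)$ near the other. Put $d(g)=\int\tilde w^3$. Since $H^1(M)=0$, this is independent of $\tilde w$. It is additive under composition and invariant under isotopy. Up to sign, it is the cube of the generator of $H^2$ of the twisted double $W_0\cup_g(-W_0)$.

The manifold $\CP^3$ is the union of tubular neighbourhoods of two disjoint lines. Each is diffeomorphic to $S^2\times D^4$, since the normal bundles have $w_2=0$. After reflections in the factors, the gluing map is a diffeomorphism $g_0$ as above, and $d(g_0)=\pm1$.

We claim that $d(g)=0$ if $g$ is a contactomorphism. Remove $W_0$ from $T^*S^2\times\CP^1$ and glue it back by $g$, obtaining a manifold $\widehat Z$. By \cite[Propositions 2.2 and 2.3]{BGZ}, there are an oriented $4$-manifold $\mathcal M$ and a proper map $\mathrm{ev}\colon\mathcal M\times\CP^1\to\widehat Z$ of degree one. It sends each $\CP^1$ to the homology class of $\{v\}\times\CP^1$, for $v$ near infinity.

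The forms $w$ and $\tilde w$ define a class $w_g\in H^2_c(\widehat Z;\R)$ with $\int w_g^3=\pm d(g)$. This class vanishes on those spheres. By the K\"unneth formula, $\mathrm{ev}^*w_g$ is pulled back from $\mathcal M$, so its cube is zero. This proves the claim.

The contact structures $(g_0^j)_*\xi$, $j\in\Z$, are contactomorphic and subcritically fillable. They all have $c_1=0$, so they are homotopic as almost contact structures \cite[Corollary 2.3]{DGZ}. If the $i$th and $j$th were isotopic, then $g_0^{i-j}$ would be isotopic to a contactomorphism, and the claim would give $i=j$. \qed

\end{document}
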